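\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\IR}{\mathbf{R}}
\newcommand{\IF}{\mathbf{F}}
\newcommand{\IQbar}{\overline{\mathbf{Q}}}
\newcommand{\Qab}{\mathbf{Q}^{\rm ab}}
\newcommand{\unr}{^{\rm unr}}
\newcommand{\tors}[1]{#1_{\rm tors}}
\newcommand{\gal}[1]{{\rm Gal}({#1})}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\ord}{{\rm ord}}

\begin{document}

\title[Uniform Height Gaps over Infinite Extensions]
{Uniform Height Gaps on Elliptic Curves over Infinite Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

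\begin{abstract}
Let $E$ be an elliptic curve over $\IQ$. By theorems of Baker, Silverman, and
Habegger, the N\'eron-Tate height has a gap at zero on $E(\Qab)$ and even on
$E(\IQ(\tors{E}))$. We prove lower bounds for these gaps that do not decay with
the height of $E$. Over $\Qab$ our bound involves only the stable Szpiro ratio,
and it gives Lang's height inequality over $\Qab$ for curves of prime conductor.
Over the torsion field it also involves a power of one supersingular prime. The
main new tool is a growth estimate for sums of Galois conjugates, derived from
the weak polynomial Freiman-Ruzsa theorem. We also show that the torsion points
of almost all pairs of elliptic curves generate a field with the Bogomolov
property.
\end{abstract}

\maketitle

\section{Introduction}

A field of algebraic numbers has the Bogomolov property if the positive values
of the Weil height $h$ on it stay away from zero. Amoroso and Dvornicich
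\cite{AD} established this for the maximal abelian extension $\Qab$ of $\IQ$.
Let $E$ be an elliptic curve over $\IQ$ with N\'eron-Tate height $\hat h$. Baker
\cite{Baker} and Silverman \cite{SilAb} found the corresponding gap for $\hat h$
on $E(\Qab)$. Habegger \cite{Hab} extended both results to the much larger field
$\IQ(\tors{E})$ generated by the torsion points of $E$.

Habegger asked whether his two gaps are bounded from below independently of $E$.
There are two separate obstacles. His proof uses a prime $p$ of supersingular
reduction, and this prime depends on $E$. Moreover, the local terms of $\hat h$
take negative values as large as the height of $E$, and these swamp whatever is
gained at a fixed prime. The second obstacle is already present over $\Qab$, and
it is the one we address in this paper.

Let $j$ be the $j$-invariant of $E$ and $h(E)=\max\{1,h(j)\}$. We write
$\Delta(E)$ for the denominator of $j$, $N(E)$ for the product of the primes
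dividing $\Delta(E)$, and $\omega(E)$ for their number. The stable Szpiro ratio
is
\[
\sigma(E)=\frac{\log\Delta(E)}{\log N(E)},
\]
with $\sigma(E)=1$ if $j\in\IZ$. If $E$ is semistable this is the usual Szpiro
ratio, which is bounded according to Szpiro's Conjecture.

\begin{theorem}\label{thm:tors}
For each $m\ge1$ there is $c=c(m)>0$ with the following property. Let $p\ge5$ be
a prime, let $E_1,\dots,E_m$ be elliptic curves over $\IQ$ with good
supersingular reduction at $p$, and let $F$ be the field generated by all their
torsion points. If $E$ is an elliptic curve over $\IQ$ with good reduction at
$p$ and $A\in E(F)$ has infinite order, then
\[
\hat h(A)\ge p^{-c}\,\sigma(E)^{-12}.
\]
\end{theorem}

Habegger's setting is $m=1$ and $E=E_1$, where a suitable $p$ exists by the
Theorem of Elkies \cite{Elkies}. We make no assumption on the images of the
Galois representations. Over $\Qab$ the auxiliary prime disappears, and the
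bound can even grow with the curve.

\begin{theorem}\label{thm:ab}
There is an absolute constant $c>0$ with the following property. If $E$ is any
elliptic curve over $\IQ$ and $A\in E(\Qab)$ has infinite order, then
$\hat h(A)\ge c\,\sigma(E)^{-14}$. If $j\notin\IZ$, then moreover
\[
\hat h(A)\ge\frac{c}{\sigma(E)^{14}}\,\frac{\log N(E)}{\omega(E)}.
\]
\end{theorem}

So one positive constant works for all curves with integral $j$-invariant. Under
Szpiro's Conjecture the same holds for all semistable curves, and the least
positive height on $E(\Qab)$ then tends to infinity with the conductor. If the
conductor $N$ of $E$ is prime, then $\sigma(E)\le5$ by Mestre and Oesterl\'e
\cite{MO} together with modularity. In this case we get $\hat h(A)\gg\log N$ on
all of $E(\Qab)$ without any hypothesis. This is the inequality that Lang
conjectured for rational points.

To remove $\sigma(E)$ from Theorem \ref{thm:ab} one would need an absolute lower
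bound on $E(\IQ)$, which is an open problem. Our third result holds for any
Szpiro ratio. It says that once $p$ is fixed, points of very small degree are
the only obstruction to uniformity.

\begin{theorem}\label{thm:transfer}
For each $m\ge1$ there is $c=c(m)>0$ with the following property. Let $p$, $F$,
$E$, and $A$ be as in Theorem \ref{thm:tors} and suppose $\hat h(A)\le p^{-c}$.
Then there is $C\in E(F)$ of infinite order with
\[
\hat h(C)\le p^9\,\hat h(A)\quad\text{and}\quad
[\IQ(C):\IQ]\le p^{4m}\,h(E)^{c/\log(1/\hat h(A))}.
\]
\end{theorem}

For example, fix $p$, $m$, and $\eta>0$. If $h(E)$ is large and
$\hat h(A)\le h(E)^{-\eta}$, then the degree of $C$ is bounded.

Let us compare these theorems with earlier work. Over a number field, Hindry and
Silverman \cite{HS} proved Lang's inequality with a constant depending on the
degree and the Szpiro ratio. David \cite{David} and Petsche \cite{Petsche} made
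this dependence polynomial. All these bounds tend to zero with the degree. Over
infinite extensions, the constants in \cite{Baker,SilAb,Hab} depend on $E$, and
the explicit bounds of Baker and Petsche \cite{BP} decay like a power of $h(E)$.
For the Weil height, Frey \cite{Frey} made Habegger's theorem explicit. It was
extended to other Galois representations by Amoroso and Terracini and by Conti,
Piras, and Terracini \cite{CPT}; we refer to the survey \cite{Terracini}. Mello
\cite{Mello} recently used one supersingular prime to obtain the exponent
$1+o(1)$ in the elliptic Lehmer problem, again with constants depending on $E$.

Here is an outline of the proofs. Suppose we have $T$ points of small height
that are close to each other at many places. Averaging over their differences
divides the negative local terms by roughly $T$. So we reach a contradiction
once $T$ exceeds a fixed power of $h(E)$. Multiples of a given point $A$ are too
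expensive for this purpose, and there may be too few conjugates. On the other
hand, the method of Hindry and Silverman suffices when the degree $d$ of $A$ is
below a small power of $h(E)$. To cover the range in between we need, for any
given $s$, at least $d^s$ points of height $O_s(\hat h(A))$.

We obtain them as sums of boundedly many conjugates of $A$. Combinations of
conjugates were used by Galateau and Mah\'e \cite{GM} in connection with
Lehmer's problem. Linear independence is not enough in our situation, since the
conjugates may span a group whose rank is only about $\log d$. We use instead
the weak polynomial Freiman-Ruzsa theorem over the integers, due to Gowers,
Green, Manners, and Tao \cite{GGMT,GMT}. If the sums grow slowly, it confines
the conjugates to a few translates of a subspace of small dimension. An entropy
argument makes this subspace Galois stable, and this contradicts bounds for the
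order of finite linear groups.

The $p$-adic closeness comes from Habegger's method, which goes back to
\cite{AD}. We use his central automorphisms and his higher ramification groups.
As in \cite{CPT}, the normal closures of these groups govern the descent.

The same local analysis bounds the Weil height on $F$ from below by
$p^{-12(m+1)}$, see Proposition \ref{prop:weil}. This leads to statistical
answers to two of Habegger's questions: the one on uniformity, and whether
$\IQ(\tors{E},\tors{E'})$ has the Bogomolov property. For elliptic curves
$E_1,\dots,E_m$ over $\IQ$ with joint torsion field $F$, let
$\epsilon(E_1,\dots,E_m)$ be the infimum of the positive values of $h$ on $F$
and of $\hat h$ on the groups $E_i(F)$. Densities refer to the curves
$y^2=x^3+ax+b$ with integers $|a|\le H^2$ and $|b|\le H^3$ as $H\to\infty$.

\begin{corollary}\label{cor:density}
There is an absolute constant $c>0$ such that the following holds for all
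sufficiently small $\epsilon>0$.
\begin{enumerate}
\item[(i)] The curves $E$ with $\epsilon(E)<\epsilon$ have upper density at most
$\exp(-\epsilon^{-c})$.
\item[(ii)] The pairs $(E,E')$ with $\epsilon(E,E')<\epsilon$ have upper density
at most $(\log(1/\epsilon))^{-1/4}$. In particular, $\IQ(\tors{E},\tors{E'})$
has the Bogomolov property for a set of pairs of density one.
\end{enumerate}
\end{corollary}

Our results fall short of complete answers to these questions. We cannot remove
$p$ from Theorem \ref{thm:tors}, and we say nothing about a pair of curves
without a common supersingular prime. David's Conjecture, which predicts a gap
over the torsion field of every abelian variety, also remains open. In all three
problems one would have to use Frobenius elements with unbounded conjugacy
classes. We do not know whether $\omega(E)$ can be dropped from Theorem
\ref{thm:ab}.

Section \ref{sec:prelim} contains the height inequalities and Section
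\ref{sec:sums} the growth estimate. These suffice for Theorem \ref{thm:ab},
which we prove in Section \ref{sec:ab}. In Section \ref{sec:LT} we study the
ramification of $F$ at $p$. Theorems \ref{thm:tors} and \ref{thm:transfer} are
proved in Section \ref{sec:descent} and the corollary in Section \ref{sec:weil}.

\section{Preliminaries on Heights}\label{sec:prelim}

In this section $E$ is an elliptic curve over $\IQ$. The constants
$c_1,\dots,c_4$ in this section and the next are positive and absolute.

\subsection{Local Heights}

If $w$ is a place of a number field $L$ above the place $v$ of $\IQ$, then
$|\cdot|_w$ extends the standard absolute value on $\IQ_v$ and
$n_w=[L_w:\IQ_v]/[L:\IQ]$. So $\sum_{w|v}n_w=1$. We use the local heights
$\lambda_w$ from Chapter VI of \cite{SilAdv}. They do not depend on a
Weierstrass equation, they are compatible with field extensions, and
\[
\hat h(P)=\sum_w n_w\lambda_w(P)\quad\text{for}\quad 0\ne P\in E(L).
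\]
The function $\hat h^{1/2}$ is a Galois invariant seminorm that vanishes exactly
on $\tors{E}$. Let $b_2$ be the function on $\IR/\IZ$ given by $t^2-t+1/6$ on
$[0,1]$. Its Fourier coefficients are non-negative. We need the following facts.

\begin{enumerate}
\item[(L1)] Say $w$ is finite and $|j|_w\le1$. Then $\lambda_w\ge0$. If
$P\neq0$ reduces to the origin of a smooth model modulo the ideal
$\{x:|x|_w\le r\}$, where $r<1$, then $\lambda_w(P)\ge\log(1/r)$.

\item[(L2)] Say $w$ lies above the prime $\ell$ and $|j|_w>1$. The Tate
uniformization followed by the valuation is a homomorphism
$t_w:E(\IQbar_\ell)\to\IR/\IZ$ with
\[
\lambda_w(P)\ge\tfrac12 b_2(t_w(P))\log|j|_w .
\]
The uniformization is defined over an extension of $\IQ_\ell$ of degree at most
two. Hence $\gal{\IQbar_\ell/\IQ_\ell}$ acts on $t_w$ through a sign. Moreover,
$2e\,\ord_\ell(\Delta(E))\,t_w(P)=0$ if $P$ is defined over an extension of
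$\IQ_\ell$ with ramification index $e$.

\item[(L3)] Say $w$ is infinite. There is a homomorphism $t_w$ to $\IR/\IZ$ such
that $\lambda_w(P)\ge\frac1{30}\log^+|j|-c_1$ if $P\ne0$ and $t_w(P)$ lies within
$1/10$ of zero. For any set $Z$ of $T$ points we have
\[
\sum_{P\ne Q\in Z}\lambda_w(P-Q)\ge-c_1T(\log T+1+\log^+|j|).
\]
\end{enumerate}

Facts (L1) and (L2) follow from Theorems VI.4.1 and VI.4.2 of \cite{SilAdv}. The
first part of (L3) follows from the $q$-product for $\lambda_w$ in Section VI.3
there, with $\tau$ in the standard fundamental domain. Indeed,
$\frac12b_2>\frac1{30}$ on $[0,1/10]$ and $\log^+|j|=2\pi\,{\rm Im}(\tau)+O(1)$.
The second part is an inequality of Elkies, in the explicit form given by Baker
and Petsche \cite{BP}. We may assume $c_1\ge1$.

\subsection{Clusters of Small Points}

For a finite set $Z\subset E(L)$ with at least two elements we define
\[
\gamma(Z)=\sum_w n_w\max\Bigl\{0,\ \min_{P\ne Q\in Z}\lambda_w(P-Q)\Bigr\}.
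\]
This does not depend on $L$. The next lemma is the averaging argument of
\cite{HS,BP}.

\begin{lemma}\label{lem:energy}
If $\#Z=T\ge2$, then
$\gamma(Z)\le4\max_{P\in Z}\hat h(P)+c_2h(E)T^{-1/2}$ with $c_2=4c_1$.
\end{lemma}

\begin{proof}
Put $S_w=\sum_{P\ne Q}\lambda_w(P-Q)$. If the minimum in the definition of
$\gamma(Z)$ is positive at $w$, then $S_w$ is at least $T(T-1)$ times this
minimum. At the remaining places we use (L1), (L2), and (L3). In case (L2), the
sum of $b_2(t_w(P-Q))$ over all $T^2$ pairs is non-negative, so
$S_w\ge-\frac T{12}\log|j|_w$. Since $h(j)=\log\Delta(E)+\log^+|j|$ we find
\[
T(T-1)\gamma(Z)-c_1T(\log T+1+h(j))\le\sum_{P\ne Q}\hat h(P-Q)
\le4T(T-1)\max_{P\in Z}\hat h(P).
\]
The lemma follows from $\log T+2\le2T^{1/2}$ and $T-1\ge T/2$.
\end{proof}

We will mostly use the following consequence. For any $\gamma>0$,
\begin{equation}\label{eq:count}
\gamma(Z)\ge\gamma\quad\text{and}\quad\max_{P\in Z}\hat h(P)\le\frac\gamma8
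\quad\text{imply}\quad \#Z\le\left(\frac{2c_2h(E)}{\gamma}\right)^2 .
\end{equation}

\subsection{Points of Small Degree}

We now prove a crude version of the results in \cite{HS,David,Petsche}, phrased
in terms of $h(E)$ and $\sigma(E)$. We set $h_0=60c_1$.

\begin{lemma}\label{lem:lang}
Suppose $h(E)\ge h_0$. If $C\in E(\IQbar)$ has infinite order and
$D=[\IQ(C):\IQ]$, then
\[
\hat h(C)\ge c_3\frac{h(E)}{\sigma(E)^{12}D^7}.
\]
\end{lemma}

\begin{proof}
We abbreviate $\sigma=\sigma(E)$ and $\Delta=\Delta(E)$. Call a prime
$\ell\mid\Delta$ moderate if $\ord_\ell\Delta\le2\sigma$. The other primes
dividing $\Delta$ satisfy $\sum\log\ell\le(\log\Delta)/(2\sigma)$. Therefore,
\begin{equation}\label{eq:moderate}
\sum_{\ell\text{ moderate}}\log\ell\ge\frac12\log N(E)=\frac{\log\Delta}{2\sigma}.
\end{equation}
If $w$ is a place of $\IQ(C)$ above a moderate prime, then $t_w(C)$ has order at
most $4\sigma D$ by (L2). By the Pigeonhole Principle there is a positive
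integer $M\le4\sigma D$ such that the places $w\mid\Delta$ with $t_w(MC)=0$
satisfy $\sum n_w\log|j|_w\ge(\log\Delta)/(8\sigma^2D)$. If $\Delta=1$ we take
$M=1$.

Fix an infinite place $w_0$ of $\IQ(C)$, so $n_{w_0}\ge1/D$. Let $T\ge2$. Among
the points $iMC$ with $1\le i\le10T$ there are $T$ whose images under $t_{w_0}$
lie in one arc of length $1/10$. They form a set $Z$, and (L2) and (L3) give
\[
\gamma(Z)\ge\frac{\log\Delta}{96\sigma^2D}
+\frac{\max\{0,\log^+|j|-30c_1\}}{30D}\ge\frac{h(E)}{192\sigma^2D}.
\]
We take $T=\lceil(384c_2\sigma^2D)^2\rceil$. Lemma \ref{lem:energy} yields
$4(10TM)^2\hat h(C)\ge h(E)/(384\sigma^2D)$, as desired.
\end{proof}

\section{Orbits of Finite Groups and Their Sumsets}\label{sec:sums}

We call a finite group admissible if each of its nonabelian simple subquotients
is isomorphic to $\PSL_2(\IF_\ell)$ for some prime $\ell\ge5$. Abelian groups are
admissible, and so are subquotients and extensions of admissible groups. By
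Dickson's classification, a nonabelian simple subquotient of $\GL_2(\IF_\ell)$ is
$\PSL_2(\IF_\ell)$ or $A_5\cong\PSL_2(\IF_5)$. So every subquotient of
$\GL_2(\IZ/n\IZ)^m$ is admissible. This covers all Galois groups in this paper.

\begin{lemma}\label{lem:order}
An admissible subgroup of $\GL_r(\IQ)$ has order at most $e^{10r}$.
\end{lemma}

\begin{proof}
We first show by induction on the order that an admissible group $\Gamma$ has a
solvable subgroup $S$ with $(\#S)^3\ge\#\Gamma$. Say $\Gamma\ne1$ and let $N$ be a
minimal normal subgroup. If $N$ is abelian, we pull back a suitable subgroup of
$\Gamma/N$. Otherwise $N$ is a power of $\PSL_2(\IF_\ell)$, and a Sylow
$\ell$-subgroup $P$ of $N$ satisfies $(\#P)^3\ge\#N$. Let $\Gamma'$ be the
normalizer of $P$ in $\Gamma$. The Frattini argument gives $\Gamma=N\Gamma'$, so
$\#(\Gamma'/P)\ge\#(\Gamma/N)$. It suffices to pull back a suitable subgroup of
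$\Gamma'/P$.

Now let $S\subset\GL_r(\IQ)$ be finite and solvable. It preserves a lattice. By
theorems of Minkowski, $S$ acts faithfully on this lattice modulo $3$, and its
$3$-subgroups have order at most $3^{r/2+r/6+\cdots}=3^{3r/4}$. The kernel of the
action on the semisimplification of this $\IF_3[S]$-module is a $3$-group.
P\'alfy \cite{Palfy} and Wolf \cite{Wolf} proved that a solvable group acting
faithfully and completely reducibly on a finite vector space $V$ has order at
most $(\#V)^{9/4}$. Thus $\#S\le3^{3r/4}3^{9r/4}=3^{3r}$. The lemma follows as
$3^9<e^{10}$.
\end{proof}

The following result is Theorem 1.3 of \cite{GGMT}; its proof relies on
\cite{GMT}.

\begin{theorem*}[Gowers, Green, Manners, Tao]
Let $Z$ be a finite non-empty subset of $\IQ^r$ with $\#(Z+Z)\le K\#Z$. Then at
least $K^{-c_4}\#Z$ elements of $Z$ lie in one affine subspace of dimension at
most $c_4\log K$.
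\end{theorem*}

It is essential for us that $c_4$ does not depend on $r$.

\begin{proposition}\label{prop:growth}
There is an absolute constant $\kappa>0$ with the following property. Let an
admissible group $\Gamma$ act linearly on a $\IQ$-vector space $V$. Let $X$ be
the orbit of a non-zero vector and $d=\#X$. For any real $k\ge2$, the sums of at
most $k$ elements of $X$ take at least $(2d)^{\kappa\log k}$ distinct values.
\end{proposition}

Repeated summands are allowed. Some hypothesis on $\Gamma$ is needed. The orbit
of $(1,2,\dots,r)$ under the symmetric group has $r!$ elements, whereas there
are at most $(kr+1)^r$ such sums.

\begin{proof}
We may assume that $X$ spans $V$. Put $\kappa_0=1/(20c_4+10)$. We claim that
\begin{equation}\label{eq:doubling}
\#(Z+Z)\ge d^{\kappa_0}\,\#Z
\end{equation}
for every finite set $Z$ with $X\subset Z\subset V$.

Let $\xi$ be a uniformly distributed random element of $X$. For a subspace
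$U\subset V$, let $\mathbf H(U)$ be the Shannon entropy of the image of $\xi$ in
$V/U$, and set
\[
f(U)=\mathbf H(U)+\dim U.
\]

Write $K=\#(Z+Z)/\#Z$. The theorem above gives a subspace $U_0$ with
$\dim U_0\le c_4\log K$ and a set $Z'\subset Z$ inside one coset of $U_0$ with
$\#Z'\ge K^{-c_4}\#Z$. If $Z$ meets $s$ cosets of $U_0$, then $Z+Z$ contains $s$
disjoint translates of $Z'$. Hence $s\le K^{c_4+1}$ and
\begin{equation}\label{eq:fsmall}
f(U_0)\le\log s+\dim U_0\le(2c_4+1)\log K.
\end{equation}

Next we replace $U_0$ by a stable subspace, arguing as one does for
Harder-Narasimhan filtrations. Let $U$ and $U'$ be subspaces. The images of $\xi$
modulo $U$ and modulo $U'$ together determine its image modulo $U\cap U'$. Each
of them determines its image modulo $U+U'$. By submodularity of entropy,
\[
f(U\cap U')+f(U+U')\le f(U)+f(U').
\]
The function $f$ takes finitely many values. If $U$ and $U'$ minimize it, then
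so does $U+U'$. Hence there is a largest minimizing subspace, which we call $U$.
Since $\Gamma$ preserves $f$, it preserves $U$.

Now $\Gamma$ permutes the fibers of $X\to V/U$ transitively. So they have the
same cardinality, and $\log d=\mathbf H(U)+\log\#X_0$ for any fiber $X_0$. The
stabilizer of $X_0$ acts transitively on $X_0$ and fixes its centroid $b$. Thus
$X_0-b$ lies in a single $\Gamma$-orbit in $U$. Lemma \ref{lem:order}, applied to
the image of $\Gamma$ in $\GL(U)$, gives $\log\#X_0\le10\dim U$. We conclude
$\log d\le10f(U)\le10f(U_0)$, and \eqref{eq:doubling} follows from
\eqref{eq:fsmall}.

Let $Z_i$ be the set of sums of at most $2^i$ elements of $X$, including the
empty sum. Then $Z_{i+1}=Z_i+Z_i$, so $\#Z_i\ge d^{\kappa_0i}$. The multiples of
one element of $X$ show $\#Z_i\ge2^i$. Therefore,
$\#Z_i\ge(2d)^{\kappa_0i/2}$. We take $i=\lfloor\log_2k\rfloor\ge\frac12\log k$
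and $\kappa=\kappa_0/4$.
\end{proof}

\section{The Maximal Abelian Extension}\label{sec:ab}

In this section $G=\gal{\Qab/\IQ}$, while $E$ is any elliptic curve over $\IQ$
and $\sigma=\sigma(E)$. If $j\notin\IZ$, let $\ell$ be the largest moderate prime,
in the sense of the proof of Lemma \ref{lem:lang}. By \eqref{eq:moderate} it
exists and
\begin{equation}\label{eq:ell}
\log\ell\ge\frac{\log N(E)}{2\omega(E)}.
\end{equation}
If $j\in\IZ$, let $\ell=5$. In both cases we set $\gamma=\frac1{12}\log\ell$ and
remark that $\gamma>1/20$.

\begin{lemma}\label{lem:abmodule}
Say $A\in E(\Qab)$ has infinite order. There is a non-zero $C\in E(\Qab)$ with
$\hat h(C)\le(2608\,\sigma)^2\hat h(A)$ such that $Y=\IZ[G]C$ is torsion free and
$\gamma(Z)\ge\gamma$ for all finite $Z\subset Y$ with $\#Z\ge2$.
\end{lemma}

\begin{proof}
Chou \cite{Chou} proved that the torsion subgroup of $E(\Qab)$ has order
$t\le163$. The $G$-module $tE(\Qab)$ is torsion free and contains $B=tA$. We will
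take $C=\theta B$, where the absolute values of the coefficients of
$\theta\in\IZ[G]$ add up to at most $16\sigma$. It then suffices to check that
$C\ne0$ and that $\lambda_w\ge\gamma$ on $Y\smallsetminus\{0\}$ for all
$w\mid\ell$. As $Y$ is Galois stable, one embedding $\Qab\to\IQbar_\ell$ is
enough. As $G$ is abelian, $Y=\theta\,\IZ[G]B$.

Suppose first that $j\notin\IZ$. Let $I\cong\IZ_\ell^\times$ be the inertia group
at $\ell$. If $\psi^2B\ne B$ for some $\psi\in I$, we take $\theta=\psi^2-1$.
Otherwise the ramification index of $\IQ(B)$ at $\ell$ divides $4$, and we take
$\theta=8\,\ord_\ell\Delta(E)$. In either case $t_w$ vanishes on $Y$ by (L2). So
$\lambda_w\ge\frac1{12}\log|j|_w\ge\gamma$ on $Y\smallsetminus\{0\}$.

Now suppose $j\in\IZ$. Then $E$ has good reduction over
$k=\IQ_5((-5)^{1/12})$, a field containing the fifth roots of unity. For $n\ge1$
let $k_n=k\,\IQ_5\unr(\zeta_n)$, where $\zeta_n$ is a root of unity of order
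$5^n$. This field has the uniformizer $\pi=(1-\zeta_n)^{1/3}$, and $k_1$ is the
maximal unramified extension of $k$. Let $n\ge1$ be minimal with $B\in E(k_n)$.
Then $\IZ[G]B\subset E(k_n)$.

If $n=1$, let $\varphi$ be the Frobenius automorphism of $k_1/k$ and let $a$ be
the trace of Frobenius of the reduction of $E$. We take
$\theta=\varphi^2-a\varphi+5$. The roots of this polynomial are not roots of
unity, so $C\ne0$. All points of $Y$ reduce to the origin, and $k_1$ has
ramification index $12$. Hence $\lambda_w\ge\gamma$ by (L1).

If $n\ge2$, let $\psi$ generate the group $\gal{k_n/k_{n-1}}$ of order $5$ and
take $\theta=\psi-1$. Then $C\ne0$ by minimality of $n$. Since $\psi$ is wild,
$\psi(\pi)/\pi$ is a principal unit. Therefore,
\[
\left|\frac{\psi(\pi)}\pi-1\right|_5
=\left|\frac{\psi(\pi^3)}{\pi^3}-1\right|_5
=\frac{|1-\zeta_1|_5}{|1-\zeta_n|_5}\le5^{-1/5}.
\]
So $|\psi(x)-x|_5\le5^{-1/5}$ for all integers $x$ of $k_n$. By (L1) we have
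$\lambda_w\ge\frac15\log5\geq\gamma$ on $Y\smallsetminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ab}]
Let $C$ be as in the lemma and $D=[\IQ(C):\IQ]$. By \eqref{eq:ell} it is enough
to show $\hat h(C)\gg\sigma^{-12}\gamma$ with an absolute implied constant.

Define $k>0$ by $k^2\hat h(C)=\gamma/8$. We may assume that $k$ exceeds a large
absolute constant, since otherwise we are done. A sum of at most $k$ conjugates
of $C$ has height at most $\gamma/8$. Because $Y$ is torsion free, the orbit of
$C$ in $Y\otimes\IQ$ has $D$ elements. Proposition \ref{prop:growth} and
\eqref{eq:count} give
\[
(2D)^{\kappa\log k}\le\left(\frac{2c_2h(E)}\gamma\right)^2 .
\]
As $k$ is large, this implies $h(E)/\gamma\ge20h_0D^7$. In particular
$h(E)\ge h_0$, and Lemma \ref{lem:lang} yields
$\hat h(C)\ge c_3\sigma^{-12}\gamma$.
\end{proof}

\section{Supersingular Reduction and Ramification}\label{sec:LT}

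Let $p$, $E_1,\dots,E_m$, and $F$ be as in Theorem \ref{thm:tors}. We set $q=p^2$
and $G=\gal{F/\IQ}$, and we fix an embedding of $F$ into $\IQbar_p$. Let $\IQ_q$
be the unramified quadratic extension of $\IQ_p$ and $\IZ_q$ its ring of
integers.

\subsection{The Local Galois Group}

We recall the local picture from Section 3 of \cite{Hab}, using the uniformizer
$-p$. Consider any elliptic curve over $\IQ_p$ with good supersingular reduction.
Since $p\ge5$, its trace of Frobenius vanishes. So the $q$-Frobenius of the
reduction is $[-p]$, and on the formal group we have
$[-p](T)\equiv T^q \bmod p$. Thus the formal group is a Lubin-Tate module over
$\IZ_q$ for the uniformizer $-p$.

By Lubin-Tate theory, see Chapter V of \cite{Neukirch}, the field
$K_n=\IQ_p\unr(E_i[p^n])$ does not depend on the curve. Its ramification index is
$(q-1)q^{n-1}$ for $n\ge1$. The union $K_\infty$ contains $F$, because torsion of
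order prime to $p$ is unramified. Moreover,
\[
\gal{K_\infty/\IQ_q}=\IZ_q^\times\times\gal{\IQ_p\unr/\IQ_q}.
\]
The $p$-adic Tate module of any such curve is free of rank one over $\IZ_q$. The
first factor acts on it by multiplication and the second acts trivially. The
subgroup $I_n=1+p^n\IZ_q$ of the first factor has fixed field $K_n$.

We single out two elements. Let $\rho$ be the element $2$ of the first factor,
and let $\varphi$ be the $q$-Frobenius in the second. On each $E_i$ the element
$\rho$ acts as $2$ on $p$-power torsion and trivially on torsion of order prime
to $p$. The element $\varphi$ acts trivially on the former and as $-p$ on the
latter. So the images of $\rho$ and $\varphi$ in $G$ are central. By the Weil
pairing, $\rho$ raises roots of unity of $p$-power order to the fourth power.

\begin{lemma}\label{lem:metric}
Say $n\ge2$ and $\psi\in I_{n-1}$. Then $|\psi(x)/x-1|_p\le p^{-1/q}$ for all
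$x\in K_n^\times$.
\end{lemma}

\begin{proof}
A point $\pi$ of order $p^n$ in the formal group is a uniformizer of $K_n$. Its
image $\psi(\pi)$ differs from it by a point killed by $p$. So
$|\psi(\pi)-\pi|_p\le p^{-1/(q-1)}$. Since $\pi$ generates the integers of $K_n$
over those of $\IQ_p\unr$, the claim holds for units. It holds for $x=\pi$
because $|\pi|_p\ge p^{-1/(q(q-1))}$. The general case follows by
multiplicativity.
\end{proof}

\subsection{Normal Closures}

Let $N_n$ be the smallest closed normal subgroup of $G$ containing $I_n$.

\begin{lemma}\label{lem:normal}
For all $n\ge1$, the group $N_n/N_{n+1}$ is an elementary abelian $p$-group of
rank at most $4m$. Every open subgroup of $G$ contains some $N_n$.
\end{lemma}

\begin{proof}
Let $R$ be the product of the rings of $\IZ_p$-linear endomorphisms of the
$p$-adic Tate modules of the $E_i$. It contains $\IZ_q$ diagonally. The group
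$N_n$ acts trivially on torsion of order prime to $p$, so we may regard it as a
subgroup of $1+p^nR$. This proves the second claim.

Let $\mathfrak n\subset R$ be the $\IZ_p$-span of the $G$-conjugates of $\IZ_q$.
Write $\IZ_q=\IZ_p[u]$, where $u^2\in\IZ_p$ is not a square modulo $p$. The units
$1\pm u$ come from $G$, and for $x\in\mathfrak n$ we have
\[
(1+u)x(1+u)^{-1}-(1-u)x(1-u)^{-1}=\frac2{1-u^2}\,[u,x].
\]
Hence $[\IZ_q,\mathfrak n]\subset\mathfrak n$. Conjugating by $G$ gives
$[\mathfrak n,\mathfrak n]\subset\mathfrak n$.

So $p^n\mathfrak n$ is a powerful Lie lattice. By Theorem 9.8 of \cite{DDMS},
$U_n=\exp(p^n\mathfrak n)$ is a uniform pro-$p$ group. Its Frattini subgroup is
$U_{n+1}$, and the logarithm identifies $U_n/U_{n+1}$ with
$p^n\mathfrak n/p^{n+1}\mathfrak n$. The conjugates of $I_n=\exp(p^n\IZ_q)$ lie in
$U_n$ and generate this quotient. Therefore, $N_n=U_n$. Finally, the rank of
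$\mathfrak n$ is at most that of $R$, which is $4m$.
\end{proof}

Every place of $F$ above $p$ is given by $x\mapsto|g(x)|_p$ for some $g\in G$. On
a number field inside $F$, the weights $n_w$ correspond to the Haar probability
measure on $G$.

\begin{lemma}\label{lem:places}
Say $n\ge2$ and let $\psi\in G$ be conjugate to an element $\psi_0$ of $I_{n-1}$.
The set of $g\in G$ with $g\psi\equiv\psi_0g$ modulo $N_n$ has measure at least
$p^{-4m}$.
\end{lemma}

\begin{proof}
This set is a coset of the centralizer of $\psi_0$ modulo $N_n$. The conjugacy
class of $\psi_0$ in $G/N_n$ lies in $N_{n-1}/N_n$, so it has at most $p^{4m}$
elements.
\end{proof}

\section{Descending to Points of Small Degree}\label{sec:descent}

We keep the notation of Section \ref{sec:LT}. Let $E$ be an elliptic curve over
$\IQ$ with good reduction at $p$, and let $a$ be the trace of the $q$-Frobenius
on its reduction. So $|a|\le2p$. The constants $c_5,c_6,c_7$ depend only on $m$.
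We consider the central elements
\[
\theta=\varphi^2-a\varphi+q\quad\text{and}\quad
\vartheta=(\rho-2)(\rho-4)\,\theta
\]
of $\IZ[G]$. For any $P\in E(K_\infty)$, the point $\theta P$ reduces to the
origin.

\begin{lemma}\label{lem:W}
The $G$-module $W=\vartheta E(F)$ is torsion free. For $A\in E(F)$ we have
\begin{equation}\label{eq:vartheta}
\hat h(A)\le\hat h(\vartheta A)\le\tfrac14p^9\,\hat h(A).
\end{equation}
\end{lemma}

\begin{proof}
By the triangle inequality, $\vartheta$ multiplies $\hat h^{1/2}$ by a factor
between $3(p^2-2p-1)$ and $15(p+1)^2$. This gives \eqref{eq:vartheta} as $p\ge5$.

Suppose $\vartheta A$ is torsion. Then so is $A$. Hence $\theta A$ is a torsion
point in the formal group of $E$ at $p$. If the reduction is supersingular, then
$\rho$ acts on such points as $2$. If it is ordinary, then inertia acts on them
through the cyclotomic character, so $\rho$ acts as $4$. In both cases
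$\vartheta A=0$.
\end{proof}

For $n\ge1$ let $W_n\subset W$ be the submodule fixed by $N_n$, and put $W_0=0$.
These modules are $G$-stable, their union is $W$, and $W_n\subset E(K_n)$ for
$n\ge1$. The quotients $W_n/W_{n-1}$ are torsion free because $W$ is. The next
lemma counts small points in each quotient, uniformly in $n$.

\begin{lemma}\label{lem:counting}
Let $n\ge1$. The points $P\in W_n$ with $\hat h(P)\le p^{-c_5}$ lie in at most
$(p\,h(E))^{c_5}$ classes modulo $W_{n-1}$.
\end{lemma}

\begin{proof}
Put $\gamma=p^{-4m-2}$ and $T=(2c_2h(E)/\gamma)^2$. Let $Z\subset W_n$ be a finite
set of points of height at most $\gamma/(8(p+1)^4)$. It suffices to show that $Z$
meets at most $T^{4m}$ classes.

Suppose $n=1$. The operator $\theta$ is injective on $W$ by the triangle
inequality, and the points of $\theta Z$ have height at most $\gamma/8$. Let
$0\ne P\in W_1$ and $g\in G$. Then $g\theta P=\theta gP$ lies in $E(K_1)$ and
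reduces to the origin. So $\lambda_w(\theta P)\ge(\log p)/(q-1)\ge\gamma$ for all
$w\mid p$, by (L1). Now \eqref{eq:count} gives $\#Z=\#\theta Z\le T$.

Suppose $n\ge2$. Let $\psi$, $\psi_0$, and $g$ be as in Lemma \ref{lem:places}.
For $P\in W_n$ we have $g(\psi-1)P=(\psi_0-1)gP$ with $gP\in E(K_n)$. By Lemma
\ref{lem:metric} this point reduces to the origin modulo the ideal
$\{x:|x|_p\le p^{-1/q}\}$. Thus all non-zero points of $(\psi-1)W_n$ satisfy
$\lambda_w\ge1/q$ on one and the same set of places of total weight at least
$p^{-4m}$. The points of $(\psi-1)Z$ have height at most $\gamma/8$. So
\eqref{eq:count} gives $\#(\psi-1)Z\le T$.

By Lemma \ref{lem:normal}, the group $N_{n-1}/N_n$ is generated by $r\le4m$ such
elements $\psi_1,\dots,\psi_r$. The map
$P\mapsto((\psi_1-1)P,\dots,(\psi_r-1)P)$ on $W_n$ has kernel $W_{n-1}$, and it
takes at most $T^{4m}$ values on $Z$.
\end{proof}

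We now play this upper bound off against Proposition \ref{prop:growth}.

\begin{proposition}\label{prop:descent}
Say $A\in E(F)$ has infinite order and $\hat h(A)\le p^{-c_6}$. There are a point
$C\in E(F)$ of infinite order and an integer $d\ge1$ with
\[
\hat h(C)\le p^9\hat h(A),\qquad[\IQ(C):\IQ]\le p^{4m}d,\qquad
(2d)^{\log(1/\hat h(A))}\le h(E)^{c_6}.
\]
\end{proposition}

\begin{proof}
Put $B=\vartheta A\ne0$ and let $n\ge1$ be minimal with $B\in W_n$. Let $d$ be the
cardinality of the $G$-orbit of $B$ in $W_n/W_{n-1}$.

If $n=1$ we take $C=B$, which has degree $d$. If $n\ge2$ we choose
$\psi\in N_{n-1}$ with $\psi B\ne B$ and take $C=(\psi-1)B$. For $g\in G$ the
point
\[
gC=(g\psi g^{-1}-1)\,gB
\]
depends only on the class of $g\psi g^{-1}$ in $N_{n-1}/N_n$ and on the class of
$gB$ modulo $W_{n-1}$. So $C$ has at most $p^{4m}d$ conjugates. In both cases $C$
is a non-zero element of $W$, and $\hat h(C)\le4\hat h(B)\le p^9\hat h(A)$.

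Let $L=\log(1/\hat h(A))$, so $L\ge c_6\log p$, and let $k=e^{L/4}$. If
$c_6\ge2c_5+18$, then $k\ge2$ and $k^2\hat h(B)\le p^{-c_5}$. So Lemma
\ref{lem:counting} applies to all sums of at most $k$ conjugates of $B$. The
group $G$ acts on the span of these conjugates in $(W_n/W_{n-1})\otimes\IQ$
through an admissible quotient. Proposition \ref{prop:growth} yields
\[
(2d)^{\kappa L/4}\le(p\,h(E))^{c_5}.
\]
If also $c_6\ge8c_5/(\kappa\log2)$, then $(2d)^{\kappa L/8}\ge p^{c_5}$. We divide
and obtain $(2d)^{L}\le h(E)^{8c_5/\kappa}\le h(E)^{c_6}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:tors} and \ref{thm:transfer}]
Theorem \ref{thm:transfer} is contained in the proposition. For Theorem
\ref{thm:tors} we may assume $\hat h(A)\le p^{-c_7}$, where $c_7\ge c_6$ is large.
With $C$ and $d$ as in the proposition we get
\[
h(E)\ge(2d)^{(c_7/c_6)\log p}\ge h_0\,(p^{4m}d)^7\ge h_0\,[\IQ(C):\IQ]^7.
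\]
Lemma \ref{lem:lang} implies $\hat h(C)\ge c_3\sigma(E)^{-12}$. So
$\hat h(A)\ge c_3p^{-9}\sigma(E)^{-12}$.
\end{proof}

\section{The Weil Height and Densities}\label{sec:weil}

No counting of small points is needed for the Weil height. We replace Lemma
\ref{lem:energy} by a standard Vandermonde estimate. For an algebraic number
$z\neq1$ we put $\Lambda(z)=\sum_{w|p}n_w\log^+(1/|z-1|_w)$.

\begin{lemma}\label{lem:vandermonde}
Say $z\ne0$ is not a root of unity and $0<\gamma\le1$. If $\Lambda(z)\ge\gamma$,
then $h(z)\ge\gamma^3/4$.
\end{lemma}

\begin{proof}
Let $T\ge2$. The polynomial $\prod_{0\le i<i'<T}(X^{i'-i}-1)$ has degree
$(T^3-T)/6$ and vanishes to order $T(T-1)/2$ at $1$. By Hadamard's inequality it
is bounded by $T^{T/2}$ on the unit circle. The product formula for its value at
$z$ gives
\[
\Lambda(z)\le\frac{\log T}{T-1}+\frac{T+1}3h(z)\le T^{-1/2}+\frac{T+1}3h(z).
\]
Now take $T=\lceil4/\gamma^2\rceil$.
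\end{proof}

\begin{proposition}\label{prop:weil}
Let $p$ and $F$ be as in Theorem \ref{thm:tors}. If $x\in F^\times$ is not a root
of unity, then $h(x)\ge p^{-12(m+1)}$.
\end{proposition}

\begin{proof}
The central element $(\rho-4)(\varphi-q)$ of $\IZ[G]$ kills all roots of unity.
It multiplies $h$ by a factor between $3(q-1)$ and $5(q+1)$. So its image in
$F^\times$ is a torsion free $G$-module. Let $y\neq1$ be the image of $x$, let
$n\ge1$ be minimal such that $N_n$ fixes $y$, and put $\gamma=p^{-4m-2}$.

If $n\ge2$, some conjugate $\psi$ of an element of $I_{n-1}$ moves $y$. Then
$z=\psi(y)/y$ is not a root of unity. Lemmas \ref{lem:metric} and
\ref{lem:places} give $\Lambda(z)\ge\gamma$.

If $n=1$, put $z=\varphi(y)/y^q$. This is not a root of unity, as
$h(z)\ge(q-1)h(y)$. Recall that $\varphi$ is central and that all conjugates of
$y$ lie in $K_1$. Say $w\mid p$. If $|y|_w=1$, then $|z-1|_w\le p^{-1/(q-1)}$.
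Otherwise $\bigl|\log|z|_w\bigr|=(q-1)\bigl|\log|y|_w\bigr|\ge\log p$. Therefore
$\Lambda(z)+2h(z)\ge1/q$. So $\Lambda(z)\ge\gamma$ or $h(z)\ge1/(4q)$.

In all cases $h(z)\ge\gamma^3/4$ by Lemma \ref{lem:vandermonde}. The proposition
follows from $h(z)\le5(q+1)^2h(x)$ and $20(q+1)^2\le p^6$.
\end{proof}

\begin{lemma}\label{lem:szpiro}
The curves with $\sigma(E)\le13$ have density one.
\end{lemma}

\begin{proof}
There are $\asymp H^5$ pairs $(a,b)$, and $n=4a^3+27b^2$ satisfies
$0<|n|\le31H^6$. By Rankin's trick, $O(H)$ such integers have any given radical.
So $O(H^2)$ of them have radical at most $H$. Each arises from $O(H^2)$ pairs, as
$n$ and $a$ determine $b^2$. Furthermore, $O(H^{9/2})$ pairs satisfy
$\gcd(a,b)>H^{1/2}$. We discard all these pairs.

Since $j=6912a^3/n$, a prime that divides $n$ but not $6\gcd(a,b)$ divides
$\Delta(E)$. For the remaining pairs we get $N(E)\ge H^{1/2}/6$ and
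$\Delta(E)\le31H^6$. Thus $\sigma(E)\le13$ if $H$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $m\in\{1,2\}$. Suppose $E_1,\dots,E_m$ have stable Szpiro ratio at most $13$
and a common supersingular prime $p$ with $5\le p\le x$. By Theorem
\ref{thm:tors} and Proposition \ref{prop:weil} we have
$\epsilon(E_1,\dots,E_m)\ge x^{-c_8}$ with $c_8$ absolute. We take
$x=\epsilon^{-1/c_8}$.

Let $\delta_p$ be the proportion of $(a,b)\in\IF_p^2$ that define a supersingular
elliptic curve. By Lemma \ref{lem:szpiro} and the Chinese Remainder Theorem, the
tuples with $\epsilon(E_1,\dots,E_m)<\epsilon$ have upper density at most
\[
\prod_{5\le p\le x}(1-\delta_p^m)\le\exp\Bigl(-\sum_{5\le p\le x}\delta_p^m\Bigr).
\]
Using Deuring's formula for $\delta_p$, Fouvry and Murty \cite{FM} showed
\[
\sum_{p\le x}\delta_p\sim\frac\pi3\frac{\sqrt x}{\log x}.
\]
This proves (i). Partial summation gives
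$\sum_{p\le x}\delta_pp^{-1/2}\sim\frac\pi6\log\log x$. By the Cauchy-Schwarz
inequality and $\sum_{p\le x}1/p\sim\log\log x$ we find
\[
\sum_{p\le x}\delta_p^2\ge\Bigl(\frac{\pi^2}{36}+o(1)\Bigr)\log\log x.
\]
Part (ii) follows because $\pi^2/36>1/4$.
\end{proof}

\end{document}
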